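\documentclass[12pt]{amsart}
\usepackage[a4paper, margin=27mm]{geometry}
\usepackage{amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Pone}{\mathbb{P}^{1}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\E}{\mathrm{E}}

\title[Generic nondegeneracy for point vortices]{Generic nondegeneracy of relative equilibria of point vortices}
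\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $N\geq2$, we prove that all rotating relative equilibria of the planar $N$-vortex problem are nondegenerate when the circulations lie outside an algebraic hypersurface. For positive circulations, generic nondegeneracy was announced without proof by Palmore in 1982. Our theorem strengthens the recent generic finiteness theorem of Xue, and it gives the exact generic number of complex relative equilibria, which is $1,5,56,1104,33384$ for $N=2,\ldots,6$. The proof combines a non-archimedean degeneration of one circulation, a cluster argument that finds all limits, and an induction on the critical orbits of a rational map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All fields in this paper have characteristic zero, and all vortices are labeled.

\subsection{Relative equilibria and the main theorem}
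Let $I$ be a finite set and let $(\Gamma_i)_{i\in I}$ be nonzero elements of a field, called \emph{circulations}. For $C\subseteq I$ and a family $x=(x_i)_{i\in C}$ with pairwise distinct entries, put
\[
\Gamma_C:=\sum_{i\in C}\Gamma_i,\qquad e(C):=\sum_{\{i,j\}\subseteq C,\ i\neq j}\Gamma_i\Gamma_j,\qquad T(x)_i:=\sum_{j\in C\setminus\{i\}}\frac{\Gamma_j}{x_i-x_j}.
\]

Take $I=\{1,\ldots,N\}$ with $N\geq2$, and real circulations. Point vortices at distinct positions $z_1,\ldots,z_N\in\C$ move according to Helmholtz's equations $2\pi\sqrt{-1}\,\dot{\overline{z}}_i=T(z)_i$. A configuration is a \emph{rotating relative equilibrium} if, after a translation,
\begin{equation}\label{eq:real}
T(z)_i=\lambda\overline{z}_i\quad(1\leq i\leq N)
\end{equation}
for some $\lambda\in\R^\times$. It then rotates rigidly with angular velocity $\lambda/2\pi$. Equation~\eqref{eq:real} says that $z$ is a critical point of
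\[
G_\lambda(z):=H(z)+\lambda\sum_i\Gamma_i|z_i|^2,\qquad H(z):=-\sum_{i<j}\Gamma_i\Gamma_j\log|z_i-z_j|^2.
\]
The relative equilibrium is \emph{nondegenerate} if the kernel of the Hessian of $G_\lambda$ is the line tangent to the rotations. We count relative equilibria up to translation, rotation and scaling.

If \eqref{eq:real} holds and $w=\lambda\overline z$, then
\begin{equation}\label{eq:free}
w=T(z),\qquad z=T(w).
\end{equation}
We consider \eqref{eq:free} for arbitrary $z,w\in\C^N$, each with pairwise distinct entries, and for complex circulations. The group $\Gm$ acts freely on the solutions by $(z,w)\mapsto(\mu z,\mu^{-1}w)$, and an orbit is called a \emph{complex relative equilibrium}. It is \emph{nondegenerate} if the Jacobian matrix of \eqref{eq:free} has a one-dimensional kernel. Up to the row factors $\Gamma_i$, this matrix is the Hessian of
\[
\sum_i\Gamma_iz_iw_i-\sum_{i<j}\Gamma_i\Gamma_j\log\bigl((z_i-z_j)(w_i-w_j)\bigr),
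\]
so the two notions of nondegeneracy agree. Different rotating relative equilibria give different orbits.

Palmore \cite{Pal82} applied Morse theory to these configurations and announced that they are all nondegenerate for almost every choice of positive circulations. As Xue points out in \cite{Xue26}, Palmore's note does not prove this statement. Nondegeneracy is the hypothesis needed for the Morse inequalities \cite{Pal82,Rob18}, and it enters Roberts' stability criterion \cite{Rob13}. It is not a direct consequence of Sard's theorem: there are only $N$ parameters for $2N-1$ independent equations, and one has to exclude a component of the total solution space that is nowhere reduced.

More is known about the weaker property of finiteness. O'Neil \cite{ONe87} treated fixed, translating and collinear configurations for generic circulations. For four vortices, O'Neil \cite{ONe07} obtained the generic upper bound $56$, and finiteness was studied further by Hampton and Moeckel \cite{HM09} and by Yu \cite{Yu23}. Yu and Zhu \cite{YZ} studied five vortices. Recently, Xue \cite{Xue26} proved for every $N$ that Zariski-generic real circulations admit at most $N^{2N}$ rotating relative equilibria.

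We prove generic nondegeneracy for every $N$ and for all signs, together with an exact count. Define integers by $\alpha_2=1$, $\beta_1=0$ and, for $n\geq2$ and $d\geq0$,
\begin{equation}\label{eq:rec}
\begin{gathered}
\beta_n=\alpha_n+n(n-2)\beta_{n-1},\qquad\beta_{n,d}=\frac{(n+d-2)!}{(n-2)!}\,\beta_n,\\
\alpha_{n+1}=(n^2+1)\alpha_n+2n(n-2)\beta_{n-1}+\sum_{\substack{q+d+r=n\\ q,r\geq2,\ d\geq0}}\frac{n!\,qr}{q!\,d!\,r!}\,\beta_{q,d}\,\beta_{r,d}.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:main}
For every $N\geq2$ there is a nonzero polynomial $\Delta_N\in\Z[\Gamma_1,\ldots,\Gamma_N]$ with the following property. If $\Gamma\in(\C^\times)^N$ and $\Delta_N(\Gamma)\neq0$, then there are exactly $\alpha_N$ complex relative equilibria, and all of them are nondegenerate. In particular, if $\Gamma$ is also real, then every rotating relative equilibrium is nondegenerate, and their number is at most $\alpha_N$.
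\end{theorem}

\begin{remark}
The values $\alpha_2,\ldots,\alpha_7$ are $1$, $5$, $56$, $1104$, $33384$, $1427880$. Thus O'Neil's bound for four vortices is the exact number of complex solutions. For five vortices, $1104$ replaces the bound $5^{10}$ of \cite{Xue26}. Our proof does not use any earlier finiteness theorem.
\end{remark}

\begin{remark}\label{rem:credit}
The strategy comes from Zhang's work \cite{Zha26} on multiplier spectra of rational maps. There a generic fiber is shown to be a single reduced point by making generic weights $t$-adically small, excluding boundary branches with a cluster identity, and applying Hensel's lemma. The operator $T$ is Zhang's $T_w$, and \eqref{eq:free} is essentially the exceptional case set aside in the proof of \cite[Proposition~3.2]{Zha26}. In our problem boundary branches do exist, so the cluster identity is used to list them.

Several other ingredients have precedents. Xia \cite{Xia91} continued central configurations from small masses. Albouy and Kaloshin \cite{AK12} studied clusters in $z$ and in $w$ separately, and Jensen and Leykin \cite{JL23} gave the masses different valuations in a Puiseux field. Khavinson and Neumann \cite{KN06} used complex dynamics to study the equation $R(x)=\overline x$ for a rational function $R$, which is the equation of a test vortex. The holes and rescalings in Section~\ref{sec:dyn} are elementary cases of those of DeMarco \cite{DeM05} and Kiwi \cite{Kiw15}.
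\end{remark}

\subsection{Idea of the proof}
Give one vortex $p$ the circulation $t$, and keep the other circulations generic. In the simplest case the other vortices converge, as $t\to0$, to a solution of \eqref{eq:free}. The limit $(x,y)$ of $(z_p,w_p)$ then satisfies
\[
y=R(x):=\sum_{j\neq p}\frac{\Gamma_j}{x-z_j},\qquad x=S(y):=\sum_{j\neq p}\frac{\Gamma_j}{y-w_j}.
\]
So $x$ is a fixed point of the rational map $S\circ R$. Nondegeneracy passes from $N-1$ to $N$ vortices if the multiplier of this fixed point is not $1$. Two difficulties remain.

First, there are other limits. The vortex $p$ may go to infinity and hold another vortex on the line $w=0$. It may also tie together two groups of vortices at different scales. We introduce two auxiliary families of equations, the pinned and the charged systems, and use the cluster identity to show that the three families together are closed under the degenerations we need.

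Second, the condition on the multiplier is not inductive by itself. The new pole of $R$ creates new fixed points, and their multipliers involve the derivatives of the old maps at preimages of $x$ and $y$. We therefore prove more: every critical point has an infinite orbit, and every relevant multiplier is either transcendental or the square of an integer $\geq2$. In the simplest case above, the two pairs of new critical points follow the rescaled map $u\mapsto s(u+1/u)$, where $s^2$ is the old multiplier. The new multipliers either have a pole at $t=0$ or tend to $(2s\pm1)^2$. The stronger statement thus reproduces itself. Hensel's lemma lifts each limit to exactly one nondegenerate solution, and counting the limits gives \eqref{eq:rec}.

\subsection{Organization}
Section~\ref{sec:sys} defines the three families, states the inductive theorem and fixes the degenerations. Section~\ref{sec:bd} finds all limits and lifts them. Section~\ref{sec:dyn} controls critical orbits and multipliers, and completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:app} contains applications and questions.

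\section{Auxiliary systems and the degeneration}\label{sec:sys}
In Sections~\ref{sec:sys}--\ref{sec:dyn}, a bar denotes reduction and never complex conjugation.

\subsection{Free, pinned and charged systems}
Let $I=A\sqcup D$ with $A\neq\emptyset$. The unknowns are $z=(z_i)_{i\in I}$ and $w=(w_i)_{i\in A}$, each with pairwise distinct entries in an algebraically closed field. We put $w_i:=0$ for $i\in D$, but $T(w)$ is formed with the indices in $A$ only. Consider the equations
\[
(\E_i)\quad w_i=T(z)_i\quad(i\in I),\qquad\qquad(\E_i')\quad z_i=T(w)_i+\frac{\nu_i}{\Gamma_iw_i}\quad(i\in A)
\]
in the following three cases.
\begin{itemize}
\item The \emph{free system} $\sF(I)$ is \eqref{eq:free}. Here $A=I$, $\#I\geq2$, $\kappa:=0$, $\nu_i:=0$, and the last term of $(\E'_i)$ is absent.
\item The \emph{pinned system} $\sP(A,m)$ has $D=\{m\}$, $\kappa:=\Gamma_m$ and $\nu_i:=\kappa\Gamma_i$.
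\item The \emph{charged system} $\sC(A,D,a)$, where $a\in A$, has an additional parameter $\kappa$, and
\[
\nu_i:=\kappa\Gamma_i\quad(i\neq a),\qquad\nu_a:=\kappa\Gamma_a-c,\qquad c:=(\kappa-\Gamma_D)\Gamma_A-e(D).
\]
\end{itemize}
In the last two cases we require $w_i\neq0$ for $i\in A$. A system is \emph{generic} if its parameters (the $\Gamma_i$, and also $\kappa$ in the charged case) are algebraically independent over $\Q$.

Grouping the terms in pairs gives
\begin{equation}\label{eq:virial}
\sum_{i\in C}\Gamma_iT(x)_i=0,\qquad\sum_{i\in C}\Gamma_ix_iT(x)_i=e(C)\qquad\text{for }x=(x_i)_{i\in C}.
\end{equation}
By the first identity, every solution satisfies $\sum_{i\in A}\Gamma_iw_i=0$. Hence pinned and charged systems with $\#A=1$ have no solutions. In all three cases $\sum_{i\in A}\nu_i=e(I)-e(A)$, so the second identity gives, for all $(z,w)$,
\begin{equation}\label{eq:relation}
\sum_{i\in I}\Gamma_iz_i\bigl(w_i-T(z)_i\bigr)=\sum_{i\in A}\Gamma_iw_i\Bigl(z_i-T(w)_i-\frac{\nu_i}{\Gamma_iw_i}\Bigr).
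\end{equation}

The group $\Gm$ acts on the solutions as before. We call the choice of a point in an orbit a \emph{frame}. A solution is \emph{nondegenerate} if the Jacobian matrix of the equations has a one-dimensional kernel. If $w_h\neq0$, we may take the frame $w_h=1$, and by \eqref{eq:relation} the equation $(\E_h')$ lies in the ideal generated by the others. Omitting it leaves a square system, the \emph{normalized system}. The solution is nondegenerate if and only if the Jacobian of the normalized system is invertible there.

\subsection{The inductive statement}
To a solution of a generic system we attach the rational functions
\[
R(x):=\sum_{j\in I}\frac{\Gamma_j}{x-z_j},\qquad S(y):=\frac{\kappa}{y}+\sum_{j\in A}\frac{\Gamma_j}{y-w_j}.
\]
Take two copies $\Pone_z$ and $\Pone_w$ of the projective line. Let $\Phi$ be the self-map of $\Pone_z\sqcup\Pone_w$ given by $R:\Pone_z\to\Pone_w$ and $S:\Pone_w\to\Pone_z$. A change of frame conjugates $\Phi$ by scalings. We have $\Phi(\infty_z)=0_w$ and $\Phi(\infty_w)=0_z$. Neither the poles nor the points at infinity are critical. In pinned and charged systems, $0_w$ and $\infty_z$ are exchanged by $\Phi$.

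We call a point $x$ \emph{wandering} if its forward orbit is infinite and $\Phi^{\circ j}(x)\notin\{0_z,0_w\}$ for all $j\geq1$. The image of a wandering point is nonzero and wandering. A \emph{cycle} is a pair $(x,y)$ with $x,y\neq\infty$, $R(x)=y$ and $S(y)=x$. Its \emph{multiplier} is $\chi:=R'(x)S'(y)$. An element of a field is \emph{admissible} if it is transcendental over $\Q$ or is the square of an integer $\geq2$.

\begin{theorem}\label{thm:ind}
Every solution of a generic free, pinned or charged system has the following properties.
\begin{itemize}
\item[(N)] It is nondegenerate.
\item[(W)] Every critical point of $\Phi$ is nonzero and wandering. The point $0_z$ is wandering, and so is $0_w$ if the system is free.
\item[(M)] The multiplier of every cycle is admissible.
\end{itemize}
\end{theorem}

It suffices to prove this for one choice of independent parameters in one algebraically closed field. Indeed, (N) then shows that there are finitely many orbits. So the orbits, with their critical points and cycles, are all defined over the algebraic closure of the field generated by the parameters.

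\begin{lemma}\label{lem:conseq}
Consider generic systems with $\#I=n$ for which Theorem~\ref{thm:ind} holds.

\textup{(1)} For every solution, $R$ has exactly $n-1$ finite zeros, and they are simple.

\textup{(2)} A solution of $\sF(I)$ has no zero coordinate. It has exactly $n^2+1$ cycles, none with multiplier $1$.

\textup{(3)} If the theorem holds for $\sF(A\cup\{m\})$, then every solution of $\sP(A,m)$ satisfies
\[
\ell:=z_m+\sum_{j\in A}\frac{\Gamma_j}{w_j}\neq0.
\]
\end{lemma}
\begin{proof}
(1) The function $R$ has degree $n$ and a simple zero at $\infty$. By (W), no critical point is mapped to $0_w$.

(2) If $0_z$ or $0_w$ were a pole, it would be periodic, contrary to (W). Also by (W), neither point at infinity is periodic. So every fixed point of $S\circ R$ comes from a cycle. This map has degree $n^2$, and its fixed points are simple by (M).

(3) If $\ell=0$, we obtain a solution of $\sF(A\cup\{m\})$ with $w_m=0$, contrary to (2).
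\end{proof}

\subsection{The specialization}\label{sec:spec}
We prove Theorem~\ref{thm:ind} by induction on $\#I$. For a given value of $\#I$, the free and pinned systems are treated before the charged ones. The free system with two vortices is checked in \S\ref{sec:two}. For every other system with $\#A\geq2$, we single out one parameter $t$ as follows.
\begin{itemize}
\item[(S1)] For $\sC(A,D,a)$ with $D\neq\emptyset$, choose $p\in D$ and put $t=\Gamma_p$.
\item[(S2)] For $\sC(A,\emptyset,a)$, put $t=\kappa$.
\item[(S3)] For $\sP(A,p)$, put $t=\Gamma_p=\kappa$.
\item[(S4)] For $\sF(I)$ with $\#I\geq3$, choose $p\in I$ and put $t=\Gamma_p$.
\end{itemize}
Let $J:=I\setminus\{p\}$, with $J:=I$ in (S2). The indices in $J$ are called \emph{heavy}, and we put $\gamma:=\Gamma_J$.

Let $k$ be an algebraic closure of the field generated over $\Q$ by the parameters other than $t$. We work over the algebraically closed field $K:=\bigcup_{n\geq1}k((t^{1/n}))$, with its $t$-adic absolute value. Write
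\[
x\approx y\ \text{ if }\ |x-y|<|y|,\qquad x\equiv y\ \text{ if }\ |x-y|<1.
\]
Thus $x\approx y$ means that $x$ and $y$ are nonzero and have the same leading term. If $x\not\approx y$, then $|x-y|=\max(|x|,|y|)$. We always have $|\nu_i|\leq1$, and $\nu_i/t\in k^\times$ in (S2) and (S3).

Every element of $K\setminus k$ is transcendental over $\Q$. Hence $\chi\in K$ is admissible if $|\chi|>1$, and also if $|\chi|\leq1$ and $\bar\chi$ is admissible.

\begin{lemma}\label{lem:hensel}
Let $F_1,\ldots,F_r\in k(u_1,\ldots,u_r,t)$ be regular and zero at $(u^0,0)\in k^{r+1}$, and suppose that $(\partial F_i/\partial u_j)$ is invertible there. Then there is exactly one $u\in K^r$ with reduction $u^0$ and $F(u,t)=0$. The matrix $(\partial F_i/\partial u_j)$ is invertible at $(u,t)$.
\end{lemma}
\begin{proof}
Apply the multivariable Hensel's lemma (see \cite[Lemma~2.2]{Zha26}) over each complete field $k((t^{1/n}))$. The Jacobian determinant at $(u,t)$ has nonzero reduction.
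\end{proof}

\section{Clusters and boundary control}\label{sec:bd}
In this section we fix one of (S1)--(S4) and a solution $(z,w)$ over $K$. We assume Theorem~\ref{thm:ind} for all earlier systems. Put $f_i:=\Gamma_iz_iw_i$, so that $f_i=0$ for $i\in D$.

\subsection{The cluster identity}
Let $C\subseteq I$ and $x_0\in K$. By $(\E_i)$ and \eqref{eq:virial},
\begin{equation}\label{eq:clz}
\sum_{i\in C}\Gamma_i(z_i-x_0)w_i=e(C)+\sum_{i\in C}\sum_{j\in I\setminus C}\Gamma_i\Gamma_j\frac{z_i-x_0}{z_i-z_j}.
\end{equation}
Similarly, for $C\subseteq A$,
\begin{equation}\label{eq:clw}
\sum_{i\in C}\Gamma_i(w_i-x_0)z_i=e(C)+\sum_{i\in C}\sum_{j\in A\setminus C}\Gamma_i\Gamma_j\frac{w_i-x_0}{w_i-w_j}+\sum_{i\in C}\nu_i\frac{w_i-x_0}{w_i}.
\end{equation}
These are the versions of \cite[Lemma~3.3]{Zha26} that we need.

\begin{lemma}\label{lem:sep}
\textup{(1)} We have $|f_i|\leq1$ for all $i\in I$.

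\textup{(2)} If $i,j\in J$ are distinct, then $z_i\not\approx z_j$ and $w_i\not\approx w_j$.
\end{lemma}
\begin{proof}
A \emph{$z$-cluster} is a nonempty set of the form $C=\{i\colon z_i\approx x\}$, and $w$-clusters are defined in the same way. If $i\in C$ and $j\notin C$, then $|z_i-z_j|\geq|z_i|$. So \eqref{eq:clz} and \eqref{eq:clw} with $x_0=0$ give
\begin{equation}\label{eq:clsum}
\Bigl|\sum_{i\in C}f_i\Bigr|\leq1\quad\text{for every $z$-cluster or $w$-cluster }C.
\end{equation}

(1) Choose a real valuation $v_0$ on $k$ for which the $v_0(\Gamma_i)$, $i\in J$, are linearly independent over $\Q$. For a series with leading term $\mu t^q$, put $v:=(q,v_0(\mu))$. This is a valuation on $K$ with values in $\Q\times\R$, ordered lexicographically. The $v(\Gamma_i)$, $i\in I$, are linearly independent over $\Q$.

Suppose that some $|f_i|>1$, and let $L$ be the set of indices at which $v(f_i)$ is minimal. By \eqref{eq:clsum}, a cluster that meets $L$ contains at least two elements of $L$. Form a bipartite multigraph with one edge for each $i\in L$, joining the $z$-cluster of $i$ to its $w$-cluster. No vertex has degree one, so there is a circuit, possibly of length two. Let $i_1,\ldots,i_{2r}$ be its distinct edges in order. The value $v(z_i)$ is constant on each $z$-cluster, and $v(w_i)$ is constant on each $w$-cluster. Therefore
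\[
0=\sum_{j=1}^{2r}(-1)^jv(f_{i_j})=\sum_{j=1}^{2r}(-1)^jv(\Gamma_{i_j}),
\]
a contradiction.

(2) Let $C$ be a $z$-cluster, and take for $x_0$ one of the $z_i$ with $i\in C$. The left side of \eqref{eq:clz} is $\sum_{i\in C}f_i(z_i-x_0)/z_i$, which reduces to zero by (1). The double sum also reduces to zero. Hence $e(C\cap J)=0$, and $\#(C\cap J)\leq1$ because the circulations are independent. For $w$-clusters use \eqref{eq:clw}.
\end{proof}

Let $\sigma>0$ be a real number different from all $|z_i|$ and all $1/|w_i|$. Define
\[
W_\sigma:=\{i\in J\colon|w_i|>1/\sigma\},\quad Z_\sigma:=\{i\in J\colon|z_i|>\sigma\},\quad M_\sigma:=J\setminus(W_\sigma\cup Z_\sigma).
\]
These sets partition $J$, by Lemma~\ref{lem:sep}(1). Put $\phi_\sigma:=\bar f_p$ if we are in (S4) and $1/|w_p|<\sigma<|z_p|$. Otherwise put $\phi_\sigma:=0$.

\begin{lemma}\label{lem:thr}
Writing $W,M,Z$ for $W_\sigma,M_\sigma,Z_\sigma$, we have
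\begin{equation}\label{eq:thr}
e(W)+\Gamma_W\Gamma_{(A\cap J)\setminus W}+\sum_{i\in W}\bar\nu_i-e(W\cup M)=\phi_\sigma.
\end{equation}
In \textup{(S2)--(S4)}, this reads
\begin{equation}\label{eq:thrfree}
\Gamma_W\Gamma_Z-e(M)=\phi_\sigma.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:clw} with $x_0=0$, the sum of the $f_i$ over all $i\in I$ with $|w_i|>1/\sigma$ reduces to the first three terms of \eqref{eq:thr}. By \eqref{eq:clz}, the sum of the $f_i$ with $|z_i|<\sigma$ reduces to $e(W\cup M)$. An index occurring only in the second sum has $|z_iw_i|<1$, so $\bar f_i=0$. An index occurring only in the first has $|z_iw_i|>1$, so it is $p$. This proves \eqref{eq:thr}. In (S2)--(S4) we have $J\subseteq A$ and $\bar\nu_i=0$, which gives \eqref{eq:thrfree}.
\end{proof}

\subsection{The limits at the boundary}
\begin{proposition}\label{prop:lim}
In a suitable frame, $(z,w)$ has one of the following types. In types \textup{(a)--(e)}, all heavy coordinates are integral.

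In case \textup{(S1)}:
\begin{itemize}
\item[(a)] The heavy coordinates reduce to a solution of $\sC(A,D\setminus\{p\},a)$.
\end{itemize}

In cases \textup{(S2)} and \textup{(S3)}:
\begin{itemize}
\item[(b)] They reduce to a solution of $\sF(J)$.
\item[(c)] They reduce to a solution of $\sP(J\setminus\{m\},m)$ for some $m\in J$, and $w_m\approx\nu_m/(\Gamma_m\ell)$.
\end{itemize}

In case \textup{(S4)}:
\begin{itemize}
\item[(d)] They reduce to a solution of $\sF(J)$, and $(\bar z_p,\bar w_p)$ is one of its cycles.
\item[(e)] After possibly exchanging $z$ and $w$, they reduce to a solution of $\sP(J\setminus\{m\},m)$ for some $m\in J$, and
\[
z_p\approx-\Gamma_m\ell/t,\qquad w_p\approx\gamma/z_p,\qquad w_p-w_m\approx\Gamma_m/z_p.
\]
\item[(f)] There are a partition $J=W\sqcup M\sqcup Z$ and indices $a\in W$, $b\in Z$ such that, with $c:=\Gamma_W\Gamma_Z-e(M)$ and $\varepsilon:=1/z_b$,
\[
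w_a=1,\qquad\varepsilon\approx t/c,\qquad z_p-z_b\approx\Gamma_b,\qquad w_p-w_a\approx\varepsilon\Gamma_a.
\]
The family $\bigl((z_i)_{W\cup M},(w_i)_W\bigr)$ reduces to a solution of $\sC(W,M,a)$ with $\kappa=\Gamma_M+\Gamma_Z$. The family $\bigl((w_i/\varepsilon)_{Z\cup M},(\varepsilon z_i)_Z\bigr)$ reduces to a solution of $\sC(Z,M,b)$ with $\kappa=\Gamma_M+\Gamma_W$.
\end{itemize}
Here $\ell\in k^\times$ is the quantity in Lemma~\ref{lem:conseq}\textup{(3)} for the reduced solution. In \textup{(S1)} and \textup{(S3)}, moreover, $\bar z_p$ is a finite zero of the function $R$ of the reduced solution.
\end{proposition}

All the systems in this list are generic and come earlier in the induction.

\begin{proof}
\emph{Step 1.} Suppose that we are not in (S4) with $\bar f_p\neq0$. Then $\phi_\sigma=0$ for all $\sigma$. Choose a frame with $\max_{i\in J}|w_i|=1$. We claim that $(z_i)_{i\in J}$ and $(w_i)_{i\in A\cap J}$ are integral and that each has pairwise distinct reductions.

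In (S1), the coefficient of $\kappa$ in \eqref{eq:thr} is $\Gamma_{W_\sigma}$ if $a\notin W_\sigma$, and $\Gamma_{W_\sigma}-\Gamma_A$ otherwise. So $W_\sigma$ is always $\emptyset$ or $A$, and $|w_i|=1$ for all $i\in A$. For $\sigma>1$, equation \eqref{eq:thr} becomes $e(J)=e(A\cup M_\sigma)$, so $Z_\sigma=\emptyset$. For $\sigma<1$ it becomes $e(M_\sigma)=0$, so at most one heavy $z_i$ has $|z_i|<1$.

In (S2)--(S4), the polynomials $\Gamma_W\Gamma_Z$ and $e(M)$ have no monomial in common. Hence
\begin{equation}\label{eq:zero}
\phi_\sigma=0\quad\Longrightarrow\quad\#M_\sigma\leq1,\text{ and $W_\sigma$ or $Z_\sigma$ is empty}.
\end{equation}
Taking $\sigma$ slightly larger than $1$ shows that the heavy $z_i$ are integral and that at most one heavy $w_i$ has $|w_i|<1$. Taking $\sigma$ slightly smaller than $1$ shows that at most one heavy $z_i$ has $|z_i|<1$. In all cases the claim now follows from Lemma~\ref{lem:sep}(2).

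\emph{Step 2: cases \textup{(S1)--(S3)}.} In (S1) and (S3), equation $(\E_p)$ reads $\sum_{j\in J}\Gamma_j/(z_p-z_j)=0$. If $|z_p|>1$, the left side would be $\approx\gamma/z_p$. If $\bar z_p=\bar z_j$, the $j$th term would dominate. So $\bar z_p$ is finite and different from all heavy $\bar z_j$, and $(\E_p)$ can be reduced.

Now reduce the equations $(\E_i)$ for $i\in J$, and $(\E_i')$ for $|w_i|=1$. If $|w_i|=1$ for all $i\in A$, we obtain (a) or (b). Otherwise $|w_m|<1$ for one $m\in A$, and we obtain a solution of the pinned system. Then $(\E_m')$ gives $\nu_m/(\Gamma_mw_m)\equiv\ell\neq0$, which is (c).

\emph{Step 3: case \textup{(S4)} with $\bar f_p=0$.} Suppose that $z_p$ and $w_p$ are integral. Then $(\E_p)$ and $(\E_p')$ show that $\bar z_p\neq\bar z_j$ and $\bar w_p\neq\bar w_j$ for all $j\in J$. Reducing all equations gives (d).

Otherwise we may assume $|z_p|>1$. Then $(\E_p)$ gives $w_p\approx\gamma/z_p$, so $\bar w_p=0$. By $(\E_p')$, there is $m\in J$ with $\bar w_m=0$, and $z_p\approx\Gamma_m/(w_p-w_m)$. The equations with heavy index, other than $(\E_m')$, reduce to $\sP(J\setminus\{m\},m)$. Equation $(\E_m')$ gives $t/(w_m-w_p)\equiv\ell\neq0$. This is (e).

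\emph{Step 4: case \textup{(S4)} with $\bar f_p\neq0$.} Now
\[
z_pw_p=\sum_{j\in J}\frac{\Gamma_jz_p}{z_p-z_j}=\sum_{j\in J}\frac{\Gamma_jw_p}{w_p-w_j}
\]
has absolute value $|t|^{-1}>1$. So $z_p\approx z_b$ and $w_p\approx w_a$ for some $a,b\in J$, which are unique by Lemma~\ref{lem:sep}(2). Take the frame $w_a=1$. Then $\varepsilon=1/z_b\approx t/\bar f_p$.

For $1<\sigma<|t|^{-1}$ we have $a\in W_\sigma$, $b\in Z_\sigma$ and $\Gamma_{W_\sigma}\Gamma_{Z_\sigma}-e(M_\sigma)=\bar f_p$. In this polynomial, $\Gamma_a\Gamma_i$ has coefficient $+1$ exactly when $i\in Z_\sigma$, and $\Gamma_b\Gamma_i$ has coefficient $+1$ exactly when $i\in W_\sigma$. So the partition is the same for all these $\sigma$. Call it $(W,M,Z)$; then $\bar f_p=c$. Letting $\sigma$ approach the ends of the interval, we find for $i\in J$ that
\[
|w_i|\geq1\ (i\in W),\quad|w_i|\leq|t|\ (i\notin W),\quad|z_i|\geq|t|^{-1}\ (i\in Z),\quad|z_i|\leq1\ (i\notin Z).
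\]

For $\sigma$ slightly smaller than $1$, we have $\phi_\sigma=0$ and $b\in Z_\sigma$. By \eqref{eq:zero}, $|w_i|=1$ for $i\in W$, and at most one heavy $z_i$ has $|z_i|<1$. By Lemma~\ref{lem:sep}(2), each of $(z_i)_{W\cup M}$ and $(w_i)_W$ has pairwise distinct reductions. Equation $(\E_p')$ gives $z_p\approx\Gamma_a/(w_p-w_a)$. Hence $w_p-w_a\approx\varepsilon\Gamma_a$, and the term $t/(w_a-w_p)$ of $(\E_a')$ reduces to $-c/\Gamma_a$. It follows that $(\E_i)_{i\in W\cup M}$ and $(\E_i')_{i\in W}$ reduce to $\sC(W,M,a)$ with $\kappa=\Gamma_M+\Gamma_Z$. The remaining assertions of (f) follow by exchanging $z$ and $w$ and using the frame $z_b=1$.
\end{proof}

\subsection{Lifting the limits}
A \emph{limit datum} consists of the following: one of the types (a)--(f) allowed in the given case; the indices, the partition, and in (e) the choice whether to exchange $z$ and $w$; the reduced solution, or the two reduced solutions in (f); the zero $\bar z_p$ in (S1) and (S3); and the cycle $(\bar z_p,\bar w_p)$ in (d). Each reduced solution, together with its zero or cycle, is taken up to the action of $\Gm$. Proposition~\ref{prop:lim} assigns one limit datum to each orbit of solutions over $K$.

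\begin{proposition}\label{prop:lift}
This assignment is a bijection from the orbits of solutions over $K$ to the limit data. Every solution over $K$ satisfies \textup{(N)}.
\end{proposition}
\begin{proof}
Fix a limit datum. In (a)--(e), normalize at an index $h\in A\cap J$ with $\bar w_h\neq0$. In (f), normalize at $h=a$. We change variables and multiply equations by nonzero factors so that Lemma~\ref{lem:hensel} applies. In each case the Jacobian at $t=0$ will be block triangular. Its first block, or its first two blocks in (f), is the Jacobian of a normalized limit system, and is invertible by induction. We list the remaining blocks.

In (S1) and (S3), the variable $z_p$ disappears at $t=0$ from all equations except $(\E_p)$. The corresponding block is nonzero by Lemma~\ref{lem:conseq}(1). Nothing more is needed in (a) and (b). Note that the equations are regular in (b), by Lemma~\ref{lem:conseq}(2).

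In (c), put $w_m=tu$. At $t=0$ the variable $u$ occurs only in $(\E_m')$, which becomes $\ell=(\nu_m/t)/(\Gamma_mu)$. This equation has one root $u$, and the root is simple.

In (d), the equations $(\E_p)$ and $(\E_p')$ give a block in $(z_p,w_p)$ with determinant $\pm(1-\chi)\neq0$, where $\chi$ is the multiplier of the chosen cycle.

In (e), put $w_m-w_p=tu_1$, $z_p=u_2/t$ and $w_p=tu_3$. At $t=0$ the variables $u_j$ occur only in $(\E_m')$, $t\cdot(\E_p')$ and $t^{-1}\cdot(\E_p)$. These become
\[
\ell=1/u_1,\qquad u_2=-\Gamma_m/u_1,\qquad u_3=\gamma/u_2.
\]
This triangular system has one solution, and its Jacobian is invertible.

In (f), put
\[
z_p=z_b+u_1,\qquad w_p=1+\varepsilon u_2,\qquad\varepsilon=1/z_b=tu_3,
\]
and use the variables $z_i'=\varepsilon z_i$ for $i\in Z\setminus\{b\}$ and $w_i'=w_i/\varepsilon$ for $i\in Z\cup M$. At $t=0$, the equations $(\E_i)_{i\in W\cup M}$ and $(\E_i')_{i\in W\setminus\{a\}}$ become $\sC(W,M,a)$ normalized at $a$. The equations $\varepsilon\cdot(\E_i')$ for $i\in Z\cup M$ and $\varepsilon^{-1}\cdot(\E_i)$ for $i\in Z\setminus\{b\}$ become $\sC(Z,M,b)$ in the variables $(w',z')$, normalized at $b$. The three equations $(\E_p)$, $\varepsilon\cdot(\E_p')$ and $\varepsilon^{-1}\cdot(\E_b)$ become
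\[
1=\frac{\Gamma_b}{u_1},\qquad1=\frac{\Gamma_a}{u_2},\qquad w_b'=\sum_{j\in Z\setminus\{b\}}\frac{\Gamma_j}{1-z_j'}+\Gamma_M+\Gamma_W-\frac1{u_1u_3}.
\]
By the omitted equation of $\sC(Z,M,b)$, the last one says that $1/(u_1u_3)=c/\Gamma_b$. Since $c\neq0$, the only solution is $(\Gamma_b,\Gamma_a,1/c)$, and this triangular block is invertible.

By Proposition~\ref{prop:lim}, a normalized solution has the given datum exactly when the new variables reduce to the point just found. Lemma~\ref{lem:hensel} shows that there is exactly one such solution and that it is nondegenerate.
\end{proof}

\section{Critical orbits and multipliers}\label{sec:dyn}
It remains to establish (W) and (M).

\subsection{Local estimates}
Fix a frame, and let $F$ be $R$ or $S$. It has the form $\sum_j\gamma_j/(x-x_j)$ with $|\gamma_j|\leq1$. Put
\[
\bar F(x):=\sum_{|x_j|\leq1}\frac{\bar\gamma_j}{x-\bar x_j}.
\]
We identify $\xi\in\Pone(k)$ with the class of points that reduce to it. The class is \emph{regular} if it contains no pole of $F$, or if $\xi\neq\infty$ and it contains exactly one pole, whose residue is a unit. Any other class is a \emph{hole}. On a regular class, $\overline{F(x)}=\bar F(\bar x)$. On a finite class without poles, $F$ is a power series with integral coefficients. There $\overline{F'(x)}=\bar F'(\bar x)$, and by Weierstrass preparation the number of critical points in the class, with multiplicity, is the order of $\bar F'$ at $\xi$.

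Suppose that $F$ has a pole $x_0$ with residue $t$ and $|x_0|\leq1$. Write $F=F_0+t/(x-x_0)$; this defines $R_0$ and $S_0$. We say that the hole $\bar x_0$ is
\begin{itemize}
\item \emph{light} if it contains no pole of $F_0$ and $|F_0'(x_0)|=1$;
\item \emph{double} if it contains exactly one pole $x_1$ of $F_0$, the residue $\gamma_1$ is a unit, and $|x_1-x_0|=|t|$.
\end{itemize}
A point $x$ in such a hole is \emph{nearly critical} if $F_0'(x)\approx t/(x-x_0)^2$. A point $x$ that is not a pole is \emph{steep} if
\[
|F'(x)|>1\quad\text{and}\quad|F'(x)|\geq|F(x)|^2.
\]
The second inequality does not depend on the frame.

\begin{lemma}\label{lem:hole}
\textup{(1)} A light or double hole contains two distinct critical points of $F$, and they are nearly critical. Every nearly critical point satisfies
\[
(x-x_0)^2\approx t/F_0'(x_0),\qquad F(x)-F_0(x_0)\approx2t/(x-x_0).
\]
So the absolute values of $x-x_0$ and $F(x)-F_0(x_0)$ are $|t|^{1/2}$ and $|t|^{1/2}$ in a light hole, and $|t|^{3/2}$ and $|t|^{-1/2}$ in a double hole.

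\textup{(2)} Let $|x|\leq1$, and suppose that the class $\bar x$ is regular, light or double. Suppose that $x$ is neither a pole nor nearly critical, and that $\bar x$ is not critical for $\bar F$. Then either $x$ is steep, or
\[
|F'(x)|=1,\qquad|F(x)|\leq1,\qquad\overline{F(x)}=\bar F(\bar x).
\]
\end{lemma}
\begin{proof}
In a double hole we have $F_0(x)\approx\gamma_1/(x-x_1)$ and $F_0'(x)\approx-\gamma_1/(x-x_1)^2$. So a nearly critical point there has $|x-x_0|=|t|^{1/2}|x-x_1|$, which forces $|x-x_0|=|t|^{3/2}$. For $x\neq x_0$ in a light hole, and for $0<|x-x_0|<|t|$ in a double hole,
\[
F_0'(x)\approx F_0'(x_0),\qquad F_0(x)-F_0(x_0)\approx F_0'(x_0)(x-x_0).
\]
This gives the estimates in (1). If $x=x_0+u\sqrt{t/F_0'(x_0)}$, then $F'(x)/F_0'(x_0)$ reduces to $1-u^{-2}$. The simple zeros $u=\pm1$ lift to two critical points.

In (2), the assertion is clear for a regular class without poles. In a regular class with a pole, $|F'(x)|=|F(x)|^2>1$. In a hole, since $x$ is not nearly critical,
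\[
|F'(x)|=\max\bigl(|F_0'(x)|,\ |t|\,|x-x_0|^{-2}\bigr).
\]
In a double hole, $|F_0'(x)|=|F_0(x)|^2>1$, so $x$ is steep. In a light hole, $|F_0'(x)|=1$ and $|F_0(x)|\leq1$, so $|F'(x)|\geq\max(1,|F(x)|^2)$. If $x$ is not steep, then $|F'(x)|=1$ and $|x-x_0|\geq|t|^{1/2}$, so $F(x)\equiv F_0(x_0)$.
\end{proof}

In a free system with $\Gamma_p=t$, the equations $(\E_p)$ and $(\E_p')$ say that $R_0(z_p)=w_p$ and $S_0(w_p)=z_p$. The next lemma describes $\Phi$ near this pair.

\begin{lemma}\label{lem:pair}
Consider a free system with $\Gamma_p=t$. Suppose that, in some frame, $\bar z_p$ and $\bar w_p$ are nonzero light holes. Suppose that $R_0'(z_p)S_0'(w_p)\equiv s^2$, where $s\in k$ is a nonzero integer or is transcendental.

\textup{(1)} The nearly critical points in these two holes are wandering.

\textup{(2)} A cycle contained in these two holes has $\chi\equiv(2s\pm1)^2$ for one choice of sign.
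\end{lemma}
\begin{proof}
Put $\rho=R_0'(z_p)$ and $\rho'=S_0'(w_p)$, and choose square roots with $\sqrt\rho\sqrt{\rho'}\equiv s$.

(1) Use the coordinates $x=z_p+u\sqrt t/\sqrt\rho$ and $y=w_p+u\sqrt t/\sqrt{\rho'}$. For $|u|=1$, both $R$ and $S$ reduce to $u\mapsto s(u+1/u)$. Nearly critical points have $\bar u=\pm1$. If $s$ is a nonzero integer, the iterates of $\pm1$ are rational numbers of strictly increasing real modulus. If $s$ is transcendental, they are rational functions of $s$, and evaluation at $s=1$ shows that they are finite, nonzero and distinct. So the orbit is infinite and stays in the two holes, which do not contain $0_z$ or $0_w$.

(2) Put $\xi=x-z_p$ and $\eta=y-w_p$. The two cycle equations give $\xi\eta-t\approx\rho\xi^2$ and $\xi\eta-t\approx\rho'\eta^2$. So $\tau:=1-t/(\xi\eta)$ satisfies $\tau\approx\rho\xi/\eta\approx\rho'\eta/\xi$, and $\tau^2\equiv s^2$. Both $(\xi/\eta)R'(x)$ and $(\eta/\xi)S'(y)$ are congruent to $\tau-(1-\tau)$. Hence $\chi\equiv(2\tau-1)^2$.
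\end{proof}

\subsection{Two vortices}\label{sec:two}
We check Theorem~\ref{thm:ind} for $\sF(\{1,2\})$. In the frame $z_2-z_1=1$, the equations give $w$ and then $z$ explicitly. So there is one orbit, and it is nondegenerate. Multiplying $\Gamma$ and $w$ by a common constant only conjugates $\Phi$. We may therefore take $(\Gamma_1,\Gamma_2)=(1-t,t)$ and work with Puiseux series over $\overline\Q$. Then $z=w=(-t,1-t)$ and
\[
R(x)=S(x)=\frac{1-t}{x+t}+\frac{t}{x-1+t}.
\]
Both critical points lie in the light hole at $1$. They are wandering by Lemma~\ref{lem:pair}(1) with $s=1$. By induction on $j\geq1$, we have $R^{\circ(2j-1)}(0)\approx1/(jt)$ and $R^{\circ2j}(0)\approx jt$. This proves (W).

There are at most five cycles. Two are $(\zeta-t,\zeta^{-1}-t)$ with $\zeta$ a primitive sixth root of unity, and they have $\chi=1-3t(1-t)$. The other three are $(x,x)$ with $R(x)=x$. One has $x=-1-t/4+O(t^2)$ and $\chi=1+3t/2+O(t^2)$. The last two have $(x-1+t)^2\approx t/2$ and $\chi\equiv9$. All five multipliers are admissible, which proves (M).

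\subsection{Critical orbits}
We return to the setting of Section~\ref{sec:bd} and use the frame of Proposition~\ref{prop:lim}. For a free system, (W) and (M) are symmetric in $z$ and $w$, so we may assume that no exchange is made in (e). In (f), the frame $z_b=1$ is called the \emph{second frame}. Every statement about the first frame has a counterpart there, with $z$ and $w$ exchanged.

The map $\bar\Phi$ defined by $\bar R$ and $\bar S$ is the map attached to the reduced solution, and it satisfies (W) and (M). The holes are as follows.
\[
\begin{array}{c|l|l}
\text{type}&\text{holes of }R&\text{holes of }S\\\hline
\text{(a)}&\bar z_p\text{ (light)}&\text{none}\\
\text{(b)}&\bar z_p\text{ (light), only in (S3)}&0\text{ (light)}\\
\text{(c)}&\bar z_p\text{ (light), only in (S3)}&0\text{ (double)}\\
\text{(d)}&\bar z_p\text{ (light)}&\bar w_p\text{ (light)}\\
\text{(e)}&\infty&0\text{ (double)}\\
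\text{(f)}&\infty&0,\text{ and }\bar w_a=1\text{ (double)}
\end{array}
\]
Apart from $0_w$ in (b), each hole is preperiodic under $\bar\Phi$ or is mapped to $0_w$, and so is not wandering. By (W), no hole is a critical point of $\bar\Phi$, which justifies the word ``light'' in the table. Also, the orbit of a wandering point other than $0_w$ meets only regular classes. Therefore
\begin{equation}\label{eq:transfer}
\bar x\text{ is wandering for }\bar\Phi\text{ and }\bar x\neq0_w\quad\Longrightarrow\quad x\text{ is wandering for }\Phi.
\end{equation}
In (d) the class $0_w$ is regular, so \eqref{eq:transfer} holds there without the exception.

In (c) and (e), put $\theta:=\gamma/\Gamma_m$, which is transcendental. In (e), the \emph{second frame} is $z_p=1$. In that frame $w_p\equiv\gamma$, $w_m\equiv\gamma-\Gamma_m$, $R_0'(z_p)\equiv-\gamma$ and $S_0'(w_p)\equiv-1/\Gamma_m$. So Lemma~\ref{lem:pair} applies there with $s^2=\theta$. By Lemma~\ref{lem:hole}(1), the two frames give the same nearly critical points of $S$.

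\begin{proposition}\label{prop:W}
All nearly critical points, in either frame, are nonzero and wandering. Property \textup{(W)} holds for $(z,w)$.
\end{proposition}
\begin{proof}
\emph{Step 1: in types \textup{(a), (b), (c)} and \textup{(f)}, every $y\in\Pone_w$ with $|y|=|t|^{1/2}$ is wandering.} In (b), we have $\overline{S(y)}=\bar S(0)$. This point is nonzero and wandering, so \eqref{eq:transfer} applies. In the other three types,
\begin{equation}\label{eq:annulus}
xR(x)\approx\gamma'\quad(1<|x|<|t|^{-1}),\qquad yS(y)\approx\gamma''\quad(|t|<|y|<1),
\end{equation}
where $(\gamma',\gamma'')$ is $(\gamma,\kappa)$ in (a), $(\gamma,\Gamma_m)$ in (c), and $(\Gamma_W+\Gamma_M,\Gamma_M+\Gamma_Z)$ in (f). Hence $\Phi^{\circ2j}(y)\approx(\gamma'/\gamma'')^jy$, and the odd iterates have absolute value $|t|^{-1/2}$. Since $\gamma'/\gamma''$ is transcendental, $y$ is wandering.

\emph{Step 2: in types \textup{(c)} and \textup{(e)}, every $y$ with $S(y)\approx-\Gamma_m/w_m$ is wandering.} We claim that
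\[
\Phi^{\circ2j}(y)\approx-(\theta+\theta^2+\cdots+\theta^j)\,w_m\qquad(j\geq1).
\]
Indeed, if $|y'|=|y'-w_m|=|t|$, then $S(y')\approx\Gamma_m/(y'-w_m)$. If $|x'|=|t|^{-1}$, then $R(x')\approx\gamma/x'$. In (e), these estimates require in addition that $y'\not\approx w_p$ and $x'\not\approx z_p$. There
\[
w_p\approx\frac{\theta}{\theta-1}\,w_m,\qquad z_p\approx(\theta-1)\frac{\Gamma_m}{w_m}.
\]
Since $\theta$ is transcendental, all the required conditions hold at each step, and the claim follows by induction. The orbit is therefore infinite and avoids $0_z$ and $0_w$.

\emph{Step 3: nearly critical points.} We use Lemma~\ref{lem:hole}(1). In (a)--(c) we have $R_0(z_p)=0$ whenever $p$ is present. So a nearly critical point of $R$ has an image of absolute value $|t|^{1/2}$, and Step~1 applies. A nearly critical point $y$ of $S$ has $|y|=|t|^{1/2}$ in (b), and $S(y)\approx S_0(0)\approx-\Gamma_m/w_m$ in (c). So Step~1 or Step~2 applies. In (d) and (e), apply Lemma~\ref{lem:pair}(1); in (d) its hypotheses follow from (W) and (M) for $\bar\Phi$.

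In (f), let $x$ be nearly critical for $R$. Then $|R(x)-w_p|$ is $|t|^{-1/2}$ in the second frame, and hence $|t|^{1/2}$ in the first. In the first frame it follows that $|R(x)-w_a|=|t|^{1/2}$ and $|S(R(x))|=|t|^{-1/2}$. By \eqref{eq:annulus} and Step~1, $x$ is wandering. The case of $S$ is symmetric.

Nearly critical points are nonzero, because in each case either $x_0=0$ and $x\neq x_0$, or $x\approx x_0$. Here we use that $\bar z_p\neq0$ in (a)--(d) and $\bar w_p\neq0$ in (d), which holds because these points are not wandering for $\bar\Phi$.

\emph{Step 4: property \textup{(W)}.} The $2\deg\bar F-2$ critical points of $\bar F$ lie in finite classes without poles. They lift to the same number of critical points of $F$, which are nonzero and wandering by \eqref{eq:transfer}. In (a)--(e), the difference $\deg F-\deg\bar F$ is $1$ if $F$ has a pole with residue $t$, and is $0$ otherwise. In the first case, Lemma~\ref{lem:hole}(1) supplies the two missing critical points, and Step~3 applies to them.

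In (f), the first frame gives $2\#(W\cup M)-2$ critical points of $R$ with $|x|\leq1$. The second frame gives $2\#Z$ more, with $|x|=|t|^{-1}$ in the first frame. The double hole of the second frame contains two others. The total is $2\#J=2\deg R-2$, so all critical points are accounted for. The same holds for $S$.

Finally, $0_z$ is wandering by \eqref{eq:transfer}. The point $0_w$ is wandering by \eqref{eq:transfer} in (d), by Step~2 in (e), and by symmetry in (f).
\end{proof}

\subsection{Multipliers}
\begin{proposition}\label{prop:M}
Property \textup{(M)} holds for $(z,w)$.
\end{proposition}
\begin{proof}
Let $(x,y)$ be a cycle. Neither point is wandering. By Proposition~\ref{prop:W} and \eqref{eq:transfer}, neither is nearly critical, and neither reduces to a critical point of $\bar\Phi$. So Lemma~\ref{lem:hole}(2) applies to each of them whenever its class is finite and is regular, light or double. Moreover $|y|\leq1$, since otherwise $\bar x=0_z$ and $x$ would be wandering.

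\emph{Case 1: $|x|\leq1$, and also $|y|=1$ if the type is \textup{(f)}.} By Lemma~\ref{lem:hole}(2), either $|\chi|>1$ or $(\bar x,\bar y)$ is a cycle of $\bar\Phi$. Suppose the latter. If both classes are regular, then $\bar\chi$ is the multiplier of that cycle, so $\chi$ is admissible. The only cycle of $\bar\Phi$ that meets a hole is $(\bar z_p,\bar w_p)$ in (d). There Lemma~\ref{lem:pair}(2) gives $\bar\chi=(2s\pm1)^2$, where $s$ is transcendental or an integer $\geq2$. This is again admissible.

\emph{Case 2: $|x|>1$, in types \textup{(a)--(d)}.} Then $xy=xR(x)\approx\gamma$, so $0<|y|<1$. On the other hand, $xy=yS(y)$ is congruent to $\kappa$ in (a), and to $0$ in (b) and (d). This is impossible. In (c), we have $yS(y)\equiv\Gamma_my/(y-w_m)$, so $y/(y-w_m)\equiv\theta$. Therefore
\[
\chi=\frac{x^2R'(x)\cdot y^2S'(y)}{(xy)^2}\equiv\frac{\gamma\cdot\Gamma_m\theta^2}{\gamma^2}=\theta,
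\]
and $\chi$ is admissible.

\emph{Case 3: $|x|>1$, in type \textup{(e)}.} Suppose that $x\not\approx z_p$. Then $xy\approx\gamma\approx z_pw_p$, so $y\not\approx w_p$. As in Case~2 we obtain $y/(y-w_m)\equiv\theta$. This gives $y\approx\theta w_m/(\theta-1)\approx w_p$, a contradiction. Hence $x\approx z_p$.

If $y\approx w_p$, then Lemma~\ref{lem:pair}(2) in the second frame shows that $\bar\chi$ is transcendental. Suppose that $y\not\approx w_p$. Since $|S(y)|>1$ in the first frame, $y$ is steep there, and $|S'(y)|\geq|x|^2$. In the second frame this says $|S'(y)|\geq1$. In that frame $x$ lies in a light hole and $R(x)\not\equiv w_p$, so $x$ is steep. Thus $|\chi|>1$.

\emph{Case 4: the remaining cycles of type \textup{(f)}.} We have $|y|\leq1$ and, by symmetry, $|x|\leq|t|^{-1}$. Since $\gamma'\neq\gamma''$, the estimates \eqref{eq:annulus} exclude $1<|x|<|t|^{-1}$ and $|t|<|y|<1$. If $|x|=|t|^{-1}$ and $|y|\leq|t|$, we are in Case~1 for the second frame. If $|x|\leq1$ and $|y|\leq|t|$, then Lemma~\ref{lem:hole}(2) gives $|R'(x)|\geq1$ in the first frame and $|S'(y)|\geq1$ in the second. Passing from the second frame to the first multiplies $S'$ by $\varepsilon^{-2}$, so $|\chi|\geq|t|^{-2}$. Finally, if $|x|=|t|^{-1}$ and $|y|=1$, then $y$ is steep in the first frame and $x$ is steep in the second. So $|\chi|\geq|xy|^2>1$.
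\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:ind}]
Pinned and charged systems with $\#A=1$ have no solutions, and the free system with two vortices was treated in \S\ref{sec:two}. Every other system falls under one of (S1)--(S4). Propositions~\ref{prop:lift}, \ref{prop:W} and \ref{prop:M} give the inductive step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha_n'$ be the number of orbits of the generic free system with $n$ vortices. Let $\pi_n$ be that of the generic pinned system with $\#A=n$. Let $\beta_{n,d}'$ be that of the generic charged system with $\#A=n$ and $\#D=d$. Then $\alpha_2'=1$ and $\pi_1=\beta_{1,d}'=0$. By Proposition~\ref{prop:lift}, it is enough to count limit data. For $n\geq2$, Lemma~\ref{lem:conseq} gives
\[
\beta_{n,d+1}'=(n+d-1)\beta_{n,d}',\qquad\beta_{n,0}'=\alpha_n'+n\pi_{n-1},\qquad\pi_n=(n-1)(\alpha_n'+n\pi_{n-1})
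\]
in cases (S1), (S2) and (S3), respectively. In particular, $\pi_{n-1}=(n-2)\beta_{n-1,0}'$. In (S4) with $\#J=n$, the types (d), (e) and (f) contribute the three terms of
\[
\alpha_{n+1}'=(n^2+1)\alpha_n'+2n\pi_{n-1}+\sum_{\substack{q+d+r=n\\ q,r\geq2,\ d\geq0}}\frac{n!}{q!\,d!\,r!}\,qr\,\beta_{q,d}'\,\beta_{r,d}'.
\]
Comparison with \eqref{eq:rec} gives $\beta_{n,d}'=\beta_{n,d}$ and $\alpha_n'=\alpha_n$.

Let $X$ be the $\Q$-scheme of triples $(\Gamma,z,w)$ that satisfy \eqref{eq:free} and $z_2-z_1=1$. Each orbit meets this slice once and transversally. The projection $X\to\Gm^N$ is of finite type. By Theorem~\ref{thm:ind} and the count above, its geometric generic fiber consists of $\alpha_N$ reduced points. So the projection is finite \'etale of degree $\alpha_N$ over a nonempty open subset. Take for $\Delta_N$ a nonzero integer polynomial that vanishes on the complement of this subset.
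\end{proof}

\section{Applications and questions}\label{sec:app}
\subsection{Applications}
The count gives a bound for all circulations.

\begin{corollary}
For every $\Gamma\in(\C^\times)^N$, there are at most $\alpha_N$ isolated complex relative equilibria, and this bound is sharp. In particular, arbitrary nonzero real circulations admit at most $\alpha_N$ nondegenerate rotating relative equilibria.
\end{corollary}
\begin{proof}
An isolated orbit is an isolated zero of a normalized system. This system is square and depends holomorphically on $\Gamma$. So any given neighborhood of the zero still contains a zero after a sufficiently small change of $\Gamma$. Choose the change so that $\Delta_N\neq0$, and apply Theorem~\ref{thm:main}.
\end{proof}

For positive circulations, let $\sS_N$ be the quotient by rotations of the set of collision-free $z\in\C^N$ with $\sum\Gamma_iz_i=0$ and $\sum\Gamma_i|z_i|^2=1$. The critical points of $H$ on $\sS_N$ are the rotating relative equilibria.

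\begin{corollary}[Generic Morse property]
Let $\Gamma_1,\ldots,\Gamma_N>0$ and $\Delta_N(\Gamma)\neq0$. Then $H$ is a Morse function on $\sS_N$. The number of its critical points of index $j$ is at least the coefficient of $x^j$ in $\prod_{i=2}^{N-1}(1+ix)$. Every local minimum of $H$ on $\sS_N$ is a linearly stable relative equilibrium, and there is at least one.
\end{corollary}
\begin{proof}
Let $\langle u,v\rangle=\operatorname{Re}\sum\Gamma_iu_i\overline v_i$, and let $B$ be the Hessian of $G_\lambda$ at a critical point $z$. Since $H$ is translation invariant, $B(u,v)=2\lambda\langle u,v\rangle$ for every translation vector $u$. Since the gradient of $H$ is homogeneous of degree $-1$, we have $B(z,v)=4\lambda\langle z,v\rangle$. So the tangent space $V$ to the constraints is $B$-orthogonal to the complement spanned by $z$ and the translations. The kernel of $B|_V$ is therefore contained in that of $B$, which is the rotation line by Theorem~\ref{thm:main}. As $B|_V$ is the Hessian of the constrained function, $H$ is Morse on $\sS_N$.

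The function $H$ is proper and bounded below on $\sS_N$. By Arnold \cite{Arn69}, the space of $N$ distinct labeled points of $\C$ has Poincar\'e polynomial $\prod_{i=1}^{N-1}(1+ix)$. That space is homeomorphic to $\C\times\C^\times\times\sS_N$, so the Morse inequalities give the lower bounds. Finally, Roberts \cite{Rob13} proved that, for positive circulations, a relative equilibrium is linearly stable if and only if it is a nondegenerate minimum of $H$ on a level set of $\sum\Gamma_i|z_i|^2$.
\end{proof}

\subsection{Open questions}
\subsubsection*{The exceptional set}
Our proof does not produce an explicit polynomial $\Delta_N$, and it does not say how many of the $\alpha_N$ solutions can be real.
\begin{question}
What is the largest number of rotating relative equilibria for real circulations with $\Delta_N(\Gamma)\neq0$?
\end{question}

\subsubsection*{The Newtonian problem}
For the Newtonian potential, the equations of a test body define a multivalued correspondence in place of the map $\Phi$. The induction of Section~\ref{sec:dyn} does not apply to it.
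\begin{question}
For every $N$ and generic positive masses, are all planar central configurations of the Newtonian $N$-body problem nondegenerate?
\end{question}

\end{document}
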